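\documentclass{amsart}
\usepackage{amssymb, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\eps{\varepsilon}
\def\ii{\mathrm{i}}
\def\CC{\mathbb{C}}
\def\KK{\mathbb{K}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\calE{\mathcal{E}}
\def\calT{\mathcal{T}}
\def\calZ{\mathcal{Z}}
\def\trdeg{\operatorname{trdeg}}

\begin{document}
\title{Ternary recurrences with five zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, apart from an effectively computable finite list and the evident changes of variable, a nondegenerate ternary recurrence of complex numbers has at most four zeros. The number four cannot be lowered. It follows that the conjecture of Conca, Krattenthaler, and Watanabe on complete symmetric polynomials in three variables has at most finitely many exceptions.
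\end{abstract}
\maketitle

\section{Introduction}

A \emph{ternary recurrence} is a sequence $u=(u_n)_{n\in\ZZ}$ of complex numbers, not identically zero, that satisfies a relation
\[
u_{n+3}\ =\ c_1u_{n+2}+c_2u_{n+1}+c_3u_n,\qquad c_3\neq0.
\]
It is \emph{nondegenerate} if no quotient of distinct characteristic roots is a root of unity. In that case it has finitely many zeros by the Skolem--Mahler--Lech theorem, and it is an old question how many there can be. Berstel's sequence, given by $(c_1,c_2,c_3)=(2,-4,4)$ and $(u_0,u_1,u_2)=(0,0,1)$, vanishes at $0,1,4,6,13,52$, and Beukers~\cite{Be1} proved that six is the maximum for sequences of rational numbers. For complex sequences the best bound we know of is $61$, due to Beukers and Schlickewei~\cite{BS}; the bounds for arbitrary order in~\cite{Sch,AV} are much larger.

After rescaling, a ternary recurrence depends on four parameters. One therefore expects to be able to prescribe four zeros, while a fifth should be a coincidence.

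\begin{problem}
\label{problem}
Determine the ternary recurrences that have more than four, but finitely many, zeros. Is their number essentially finite?
\end{problem}

\begin{remark}
The word ``essentially'' refers to the first two items below.
\begin{enumerate}[\quad\rm(1)]
\item The sequence $c\lambda^nu_{k\pm n}$, where $c,\lambda\in\CC^*$ and $k\in\ZZ$, has as many zeros as $u$. We call it \emph{equivalent} to $u$.

\item If all zeros of $u$ lie in a progression $k+q\ZZ$, then $u_{k+qn}$ has as many zeros as $u$. We may therefore restrict attention to \emph{primitive} recurrences, those for which the differences of the zeros have greatest common divisor $1$.

\item If $v$ is a nonconstant binary recurrence and $c\in\CC$, then $v_n-c$ is a ternary recurrence. So the problem includes that of the values taken five times by a binary recurrence.
\end{enumerate}
\end{remark}

The recurrences vanishing on a given set of integers are studied by Fr\"oberg and Shapiro~\cite{FS} under the name of Vandermonde varieties. As they explain, five zeros $0,1,a+2,b+2,c+2$ correspond to a common zero of the complete symmetric polynomials $h_a,h_b,h_c$ in three variables. This is the subject of \cite[Conjecture~2.17]{CKW}:

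\begin{conjecture}
\label{conjecture}
Let $0<a<b<c$ be integers. Then $h_a,h_b,h_c$ is a regular sequence in $\CC[x_1,x_2,x_3]$ if and only if the following hold:
\begin{enumerate}[\quad\rm(1)]
\item $6$ divides $abc$;
\item $\gcd(a+1,b+1,c+1)=1$;
\item for each $m>2$, some $k\in\{a,b,c\}$ satisfies $k+2\not\equiv0,1\bmod m$.
\end{enumerate}
\end{conjecture}

The conditions are necessary by~\cite{CKW}, and the conjecture is proved in~\cite{KM} when $(a,b)$ is $(1,2)$, $(1,3)$, $(1,4)$, or $(2,3)$.

We answer the question in Problem~\ref{problem} affirmatively and effectively. Up to equivalence, only finitely many primitive ternary recurrences have more than four but finitely many zeros, and there is an algorithm that lists them. The statements are in \S\ref{section:statement}, along with infinitely many recurrences that have exactly four zeros. In \S\ref{section:h} we deduce Conjecture~\ref{conjecture} for all $c$ beyond an effectively computable bound. We have not run the algorithm, which is far from practical. Thus we prove neither that six is the maximum over $\CC$, nor the remaining cases of Conjecture~\ref{conjecture}; each is reduced to a finite computation.

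The starting point is the method used by Conca, Singh, and Soundararajan \cite[\S\S4--5]{CSS} for common zeros of three power sums, which has a precursor in~\cite{Be2}. At a conjugate where one of three terms is small, they take logarithms of a multiplicative relation among numbers close to $1$. This gives a gap principle, which they play off against a lower bound for linear forms in logarithms. In their setting the three coefficients equal $1$, while here they are unknown. In \S\ref{section:degree} we use an additional zero to eliminate the coefficients, and we apply the argument at every place, the finite ones included. The outcome is that the characteristic roots have degree at least a fixed power of the spread of the zeros. Linear forms in logarithms were applied to individual ternary recurrences in~\cite{MST}; the point here is the polynomial dependence on the degree.

In \S\ref{section:count} we bound the same degree from above by counting rational points, following the strategy of Pila and Zannier~\cite{PZ} and Habegger and Pila~\cite{HP}. The count could fail because of certain subvarieties of a torus, and these are dealt with in~\S\ref{section:geometry}. Our theorem concerns unlikely intersections of the kind addressed by the Zilber--Pink conjecture. We do not use that conjecture, which in its usual form gives no effective bound. Habegger's theorem~\cite{Ha} does not apply, since the variety that arises is covered by anomalous subvarieties.

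\section{The finiteness theorem}
\label{section:statement}

\begin{theorem}
\label{theorem:main}
There is an effectively computable integer $C$ with the following property. If a ternary recurrence has finitely many zeros, and $n_0<n_1<\dots<n_4$ are five of them, then
\[
n_4-n_0\ \le\ C\gcd(n_1-n_0,\ \dots,\ n_4-n_0).
\]
\end{theorem}

\begin{corollary}
\label{corollary:main}
Up to equivalence, only finitely many primitive ternary recurrences have at least five but finitely many zeros. These recurrences and their zeros can be effectively determined. In particular, the largest number of zeros of a nondegenerate ternary recurrence is effectively computable.
\end{corollary}

Neither statement holds with four zeros in place of five:

\begin{example}
Let $u_{n+3}=au_{n+1}+u_n$ with $(u_0,u_1,u_2)=(0,0,1)$, so that $u_3=0$. Fix $N=6k+2$ with $k\ge2$. Then
\[
u_N\ =\ \sum_{2i+3j=6k}\binom{i+j}{i}a^i
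\]
is a nonconstant polynomial in $a$ with constant term $1$. Take $a\neq0$ to be a root, so that $u$ vanishes at $0,1,3,N$. By Lemma~\ref{lemma:shape} below, the characteristic roots are distinct.

We claim that $u$ is nondegenerate. Otherwise the roots are proportional to $\zeta,1,-1-\zeta$ with $\zeta$ a root of unity. Its order $m$ is at least $4$, since the roots are distinct and nonzero, and $a\neq0$. The condition $u_N=0$ reads
\[
(-1-\zeta)^N(1-\zeta)\ =\ (\zeta^N-1)(2+\zeta)+(1-\zeta).
\]
Passing to the conjugate $\zeta=e^{2\pi\ii/m}$ gives $2^{N/2}\le3N+1$, which is false. For large $k$, Theorem~\ref{theorem:main} shows that $u$ has no further zero.
\end{example}

\begin{lemma}
\label{lemma:shape}
Let $u$ be a ternary recurrence with at least four zeros. Then $u_n=\sum A_k\alpha_k^n$, with nonzero $A_k$ and distinct nonzero $\alpha_k$, and one of the following holds:
\begin{enumerate}[\quad\rm(1)]
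\item all quotients $\alpha_j/\alpha_k$ are roots of unity, and $u$ has infinitely many zeros;
\item there are three terms, and the points $(\alpha_1^n:\alpha_2^n:\alpha_3^n)$, for $n\in\ZZ$, are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
A sequence $P(n)\alpha^n$ with $\deg P\le2$ has at most two zeros. A zero of $(An+B)\alpha^n+A'\beta^n$, where $AA'\neq0$, satisfies $|An+B|^2=|A'|^2|\beta/\alpha|^{2n}$, and this equation has at most three real solutions by Rolle's theorem. So $u$ is a combination of two or three exponentials. If there are two, then two zeros force $\alpha_1/\alpha_2$ to be a root of unity. If there are three and (2) fails, all quotients are again roots of unity. In either event the set of zeros is periodic.
\end{proof}

Let $X\subset(\CC^*)^8$ be the set of points $(x_1,\dots,x_4,y_1,\dots,y_4)$ of the form
\[
x_i=\frac{t_i}{t_0},\qquad y_i=\frac{1-t_i}{1-t_0},
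\]
where $t_0,\dots,t_4$ are distinct elements of $\CC\smallsetminus\{0,1\}$. Then $X$ is the locally closed subvariety defined by
\[
(x_i-1)(y_j-1)=(x_j-1)(y_i-1),\qquad
\prod_i(x_i-1)(y_i-1)(x_i-y_i)\prod_{i<j}(x_i-x_j)\neq0.
\]
The $t_i$ are regular functions on $X$, since $t_0=(1-y_1)/(x_1-y_1)$.

Given integers $0=n_0<n_1<\dots<n_4$, write $\nu=(n_1,\dots,n_4)$ and
\[
\calZ(\nu)\ =\ \big\{(x,y)\in(\CC^*)^2\ :\ (x^{n_1},\dots,x^{n_4},y^{n_1},\dots,y^{n_4})\in X\big\}.
\]
Thus $(x,y)\in\calZ(\nu)$ precisely if the five pairs $(x^{n_i},y^{n_i})$ are distinct and, for some $t\neq0,1$, the sequence
\begin{equation}
\label{equation:normal}
tx^n+(1-t)y^n-1
\end{equation}
vanishes at each $n_i$. In this case $t_i=tx^{n_i}$. At most two complex numbers $t$ have prescribed values of $|t|$ and $|1-t|$, so $x$ and $y$ cannot both be roots of unity.

\section{Five zeros: a lower bound for the degree}
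\label{section:degree}

From here on, the constants implied by $\ll$ and $\gg$ are absolute and effectively computable. We write $h$ for the absolute logarithmic height.

\begin{theorem}
\label{theorem:degree}
The set $\calZ(\nu)$ is finite. Each of its points $(x,y)$ is algebraic, and
\[
[\QQ(x,y):\QQ]\ \gg\ n_4^{1/8}.
\]
\end{theorem}

Fix $(x,y)\in\calZ(\nu)$, and set
\[
K=\QQ(x,y),\qquad M=n_4,\qquad D=\min\{n_2-n_1,\ n_3-n_2\}.
\]
Let $|\cdot|$ be an absolute value on $K$; if it is archimedean, we take it to come from an embedding in $\CC$. Write \eqref{equation:normal} as $A_1\alpha_1^n+A_2\alpha_2^n+A_3\alpha_3^n$ with $|\alpha_1|\ge|\alpha_2|\ge|\alpha_3|$, and put
\[
\rho=\log|\alpha_1/\alpha_3|,\qquad \eps_i=\frac{A_3\alpha_3^{n_i}}{A_1\alpha_1^{n_i}}.
\]
If $\rho>0$, there is a real number $s$ such that, for all $i$,
\begin{equation}
\label{equation:eps}
|\eps_i|=e^{-\rho(n_i-s)}\qquad\text{and}\qquad
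1+\eps_i=-\frac{A_2}{A_1}\Big(\frac{\alpha_2}{\alpha_1}\Big)^{n_i}.
\end{equation}
Eliminating $A_2/A_1$ and $\alpha_2/\alpha_1$ gives
\begin{equation}
\label{equation:relation}
(1+\eps_2)^{n_4-n_3}(1+\eps_4)^{n_3-n_2}\ =\ (1+\eps_3)^{n_4-n_2}.
\end{equation}
By \emph{reflecting} we mean substituting $M-n$ for $n$. This replaces $n_i$ by $M-n_{4-i}$, $\eps_i$ by $1/\eps_{4-i}$, and $s$ by $M-s$. It preserves $K$, $M$, $D$, $\rho$, and $(n_1-n_0)(n_4-n_3)$.

The following gap principle is modeled on \cite[Lemma~4.5]{CSS}.

\begin{lemma}
\label{lemma:gap}
Suppose $\rho>0$.
\begin{enumerate}[\quad\rm(1)]
\item In the archimedean case, $\rho D\le2\log(10M)$.
\item In the nonarchimedean case, $\rho D\le-\log|(n_1-n_0)(n_4-n_3)|$. Moreover, after reflecting if necessary, $s\le n_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\delta=e^{-\rho D/2}$, and suppose that $\delta<1/(10M)$. Reflecting, we may assume that $s\le n_2$, so that $|\eps_4|\le|\eps_3|\le\delta^2$.

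Suppose first that $s\le n_2-D/2$. Then $|\eps_2|\le\delta$. For $i\ge2$, the principal logarithm $\lambda_i$ of $1+\eps_i$ satisfies $|\eps_i|/2\le|\lambda_i|\le2|\eps_i|$. By \eqref{equation:relation}, the number
\[
(n_4-n_3)\lambda_2-(n_4-n_2)\lambda_3+(n_3-n_2)\lambda_4
\]
lies in $2\pi\ii\ZZ$. Its absolute value is at most $6M\delta<1$, so it vanishes. Hence
\[
|\eps_2|/2\ \le\ 4M|\eps_3|\ \le\ 4M\delta^2|\eps_2|,
\]
which is impossible.

Suppose next that $s>n_2-D/2$. Then $|1/\eps_0|$ and $|1/\eps_1|$ are at most $\delta$. The identities
\[
\Big(\frac{\alpha_1}{\alpha_2}\Big)^{n_4-n_3}=\frac{1+\eps_3}{1+\eps_4}
\qquad\text{and}\qquad
\Big(\frac{\alpha_2}{\alpha_3}\Big)^{n_1-n_0}=\frac{1+1/\eps_1}{1+1/\eps_0}
\]
show that $\log|\alpha_1/\alpha_2|$ and $\log|\alpha_2/\alpha_3|$ are at most $4\delta$. So $\rho D\le8M\delta<1$, contrary to our assumption on $\delta$.

(2) Reflecting, we may assume that at least two of the $n_i$ exceed $s$. For these indices $|1+\eps_i|=1$, and by \eqref{equation:eps} the same then holds for all $i$. Hence $|\eps_0|\le1$, that is, $s\le n_0$.

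Put $\delta=e^{-\rho D}$ and $m=n_4-n_3$. Then $|\eps_2|\le\delta$ and $|\eps_4|\le|\eps_3|\le\delta|\eps_2|$. If $\delta<|m|$, the binomial theorem gives
\[
|(1+\eps_2)^m-1|\ =\ |m\eps_2|\ >\ |\eps_3|,
\]
whereas \eqref{equation:relation} gives $|(1+\eps_2)^m-1|\le|\eps_3|$. So $\delta\ge|m|$, as required.
\end{proof}

We next need a bound for linear forms in two logarithms that is polynomial in the degree at every place. Absolute values on a number field are normalized to extend the usual ones on $\QQ$. In a field of degree $d$ we use Liouville's inequality $-\log|\alpha|_v\le d\,h(\alpha)$ for $\alpha\neq0$. We also use the consequence $h(\alpha)\gg d^{-2}$ of Dobrowolski's theorem~\cite{Do}, valid when $\alpha$ is neither zero nor a root of unity.

\begin{lemma}
\label{lemma:baker}
Let $v$ be a place of a number field of degree $d$. Let $\beta,\gamma$ be nonzero elements of the field, and $b$ a positive integer with $\beta^b\gamma\neq1$. Let $H\ge\max\{1,h(\beta),h(\gamma),\log b\}$. If $v$ lies over a prime $p$, assume also that $|\beta-1|_v<1$, $|\gamma-1|_v<1$, and $\log p\le H$. Then
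\[
-\log|\beta^b\gamma-1|_v\ \ll\ d^5H^4.
\]
\end{lemma}

\begin{proof}
For archimedean $v$, Matveev's theorem~\cite{Mat} bounds the left side by a constant times $d^4\log(2d)H^2\log(2b)$. Suppose that $v$ lies over $p$. If $\beta$ and $\gamma$ are multiplicatively independent, then Bugeaud and Laurent \cite[Th\'eor\`eme~3]{BL} bound it by a constant times $g\,d^4H^4/(\log p)^3$, where $g$ is the least positive integer such that $\beta^g$ and $\gamma^g$ are congruent to $1$ at $v$. Here $g=1$.

Suppose that $\beta$ and $\gamma$ are dependent, and put $\phi=\beta^b\gamma$. If $\phi$ is a root of unity, Liouville's inequality suffices. Otherwise the group generated by $\beta$ and $\gamma$ is the product of a finite cyclic group, of order $w\ll d^2$, and an infinite cyclic group $\langle\theta\rangle$. We have $|\theta-1|_v<1$ and $d^{-2}\ll h(\theta)\le H$. Also $\phi^w=\theta^{\pm k}$, where
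\[
0\ <\ k\ =\ w\,h(\phi)/h(\theta)\ \ll\ d^4bH.
\]
Set $r=p^{-1/(p-1)}$. If $r\le|\psi-1|_v<1$, then $|\psi^p-1|_v\le|\psi-1|_v^p$. Since $|\theta-1|_v\le p^{-1/d}$, the least power $q$ of $p$ with $|\theta^q-1|_v<r$ satisfies $q\le dp/(p-1)\le2d$. Now
\[
|\phi-1|_v\ \ge\ |\theta^{qk}-1|_v\ =\ |k|_v\,|\theta^q-1|_v,
\]
and Liouville's inequality gives $-\log|\phi-1|_v\le\log k+d(2dH+\log2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:degree}]
If $x$ or $y$ is transcendental, then $K$ has an absolute value that is trivial on $\QQ$ and has $\rho>0$. This contradicts Lemma~\ref{lemma:gap}\,(2). So all points of the constructible set $\calZ(\nu)$ are algebraic, and it is finite.

Let $d=[K:\QQ]$. For each place $v$ of $K$, write $\rho_v$ for the corresponding value of $\rho$, and set
\[
R\ =\ \sum_v\frac{[K_v:\QQ_v]}{d}\,\rho_v.
\]
Every quotient of two of $x,y,1$ has height at most $R$. Lemma~\ref{lemma:gap} and the product formula give
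\begin{equation}
\label{equation:height}
DR\ \ll\ \log M.
\end{equation}
For $k=D$ or $k=-D$, the integer $n_2+k$ is one of the five zeros, and so $t_2=(1-y^k)/(x^k-y^k)$. Hence $h(t_2)\ll\log M$; this way of bounding the height of a solution is used in~\cite{BS}. Up to sign, $1+\eps_2$ is a quotient of two of $t_2,1-t_2,1$, whatever the place and whether or not we reflect. Therefore $h(1+\eps_2)\ll\log M$.

We claim that each place $v$ with $\rho_v>0$ satisfies
\begin{equation}
\label{equation:local}
M\rho_v\ \ll\ d^5(\log M)^4.
\end{equation}
If $v$ is archimedean, reflect so that $s\le M/2$, and put $m=1$. If $v$ lies over $p$, reflect so that $s\le n_0$, and put $m=\gcd(n_2-n_1,\,n_3-n_2,\,n_4-n_2)$. In both cases $m\le D$ and $M\rho_v\le-2\log|\eps_4|_v$. Moreover $\eps_4=\beta^b\gamma-1$, where
\[
\beta=(\alpha_2/\alpha_1)^m,\qquad\gamma=1+\eps_2,\qquad b=(n_4-n_2)/m.
\]
By \eqref{equation:height}, we have $h(\beta)\ll\log M$. When $v$ lies over $p$, Lemma~\ref{lemma:gap}\,(2) shows that $p$ divides $(n_1-n_0)(n_4-n_3)$, so $p\le M$. In that case $|\eps_i|_v<1$ for $i\ge1$. Since $\beta$ is a product of integer powers of the numbers $(1+\eps_i)/(1+\eps_2)$ with $i\ge1$, both $\beta$ and $\gamma$ are congruent to $1$ at $v$. Lemma~\ref{lemma:baker} thus applies with $H\ll\log M$, and proves \eqref{equation:local}.

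The finite places with $\rho_v>0$ lie over at most $2\log_2M$ primes, so summing \eqref{equation:local} gives $MR\ll d^5(\log M)^5$. One of $x,y$ is not a root of unity, so $R\gg d^{-2}$. Hence $M\ll d^7(\log M)^5$, and the theorem follows.
\end{proof}

\section{Subvarieties of small defect}
\label{section:geometry}

Identify $\CC^8$ with $\CC^4\otimes\CC^2$ by $u\otimes(\omega_1,\omega_2)=(\omega_1u,\omega_2u)$. For $u\in\CC^4$ we put $u_0=0$, and call $u$ \emph{separated} if $u_0,\dots,u_4$ are distinct. A subspace is \emph{rational} if it is defined over $\QQ$.

Subvarieties of $X$ are understood to be irreducible. The smallest coset of a subtorus that contains a subvariety $V$ has a rational tangent space $T_V\subseteq\CC^8$, in logarithmic coordinates. The \emph{defect} of $V$ is
\[
\delta(V)\ =\ \dim T_V-\dim V.
\]
If $T\subseteq T_V$ is rational, we may intersect $V$ with a coset of the corresponding subtorus through a point of $V$. This gives a subvariety $V'$ with
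\[
T_{V'}\subseteq T\qquad\text{and}\qquad\dim V'\ \ge\ \dim T-\delta(V).
\]
We refer to this as \emph{cutting} $V$ with $T$.

For separated $\nu\in\CC^4$, put $W_\nu=\nu\otimes\CC^2$. Call $\nu$ \emph{exceptional} if some subvariety $V\subseteq X$ of positive dimension satisfies
\begin{equation}
\label{equation:exceptional}
\delta(V)\ \le\ \dim(T_V\cap W_\nu).
\end{equation}
This property is unaffected by scaling $\nu$. Let $\calE$ be the set of exceptional $\nu$ with $\nu_1=1$.

\begin{theorem}
\label{theorem:exceptional}
The set $\calE$ is finite, and can be effectively determined.
\end{theorem}

\begin{lemma}
\label{lemma:defect}
Let $V\subseteq X$ have positive dimension, and let $U\subseteq\CC^4$ be a two-dimensional subspace that contains a separated vector.
\begin{enumerate}[\quad\rm(1)]
\item One has $\delta(V)\ge1$.
\item For nonzero $\omega\in\QQ^2$, the space $T_V$ is not contained in $U\otimes\omega$.
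\item If $\delta(V)=1$, then $\dim V\le2$.
\item If $T_V\subseteq U\otimes\CC^2$, then $\dim V=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We regard the $t_i$ as elements of $F=\CC(V)$. Let $\calT\subset\RR^2$ be the union of the rays spanned by $e_1=(1,0)$, $e_2=(0,1)$, and $e_3=(-1,-1)$. If $V$ is a curve and $v$ is a place of $F$, then the points
\[
\pi_i(v)\ =\ \big(v(t_i),\ v(1-t_i)\big)
\]
lie on $\calT$. We first observe:
\begin{equation}
\label{equation:ray}
\text{if }\ T_V\subseteq\CC^4\otimes e_k,\ \text{ then }\ \dim T_V=4.
\end{equation}
Indeed, by the symmetry among the coordinates of $(t:1-t:-1)$, we may take $k=2$. Then the $x_i$ are distinct constants other than $0$ and $1$, and $t_0$ is not constant. So the four functions $y_i=(1-x_it_0)/(1-t_0)$ are multiplicatively independent modulo constants.

(1) Suppose that $\delta(V)=0$. By cutting, we may assume that $V$ is a curve with $\dim T_V=1$. Then $F=\CC(w)$, and $x_i,y_i$ are constant multiples of $w^{p_i},w^{q_i}$. Put $\tau_i=(p_i,q_i)$ and $\tau_0=0$.

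The five vectors $\tau_i$ are distinct. For if $\tau_i=\tau_j$ with $i\neq j$, then $t_i/t_j$ and $(1-t_i)/(1-t_j)$ are constant, so $t_j$ is constant. Then each $t_k$ and $1-t_k$ is a constant multiple of a power of $w$, which forces every $t_k$ to be constant.

At the places $w=0$ and $w=\infty$ we have $\pi_i(0)=\pi_0(0)+\tau_i$ and $\pi_i(\infty)=\pi_0(\infty)-\tau_i$. So the vector $\pi_0(0)+\pi_0(\infty)$ is an ordered sum of two points of $\calT$ in five different ways. Each vector of $\RR^2$ is uniquely a nonnegative combination of $e_1,e_2,e_3$ with some coefficient zero. If two coefficients are positive, there are only two such ordered sums. Hence all $\pi_i(0)$ lie on one ray, contradicting \eqref{equation:ray}.

(2) Suppose that $T_V\subseteq U\otimes\omega$. By (1), $V$ is a curve and $T_V=U\otimes\omega$. By \eqref{equation:ray}, $\omega$ is parallel to no $e_k$. Since $e_1+e_2+e_3=0$, a line with direction $\omega$ then meets $\calT$ in at most two points.

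A monomial with no zeros or poles is constant, so $T_V$ is spanned by the vectors $(v(x_1),\dots,v(y_4))$ as $v$ runs over the places of $F$. Write such a vector as $u\otimes\omega$. Then $\pi_i(v)=\pi_0(v)+u_i\omega$, so $u_0,\dots,u_4$ take at most two values. Thus $U$ is spanned by two vectors with this property, and the five entries of any vector of $U$ take at most four values. This is a contradiction.

(3) Suppose that $\delta(V)=1$ and $\dim V\ge3$. By cutting and (1), we may assume that $\dim V=3$ and $\dim T_V=4$. Now $\dim T_V$ is the rank, modulo constants, of the group generated by all $t_i/t_j$ and $(1-t_i)/(1-t_j)$. So we may renumber, and assume that $t_0,t_1,t_2$ are algebraically independent. Then $x_1,y_1,x_2,y_2$ are multiplicatively independent modulo constants, and $x_3,y_3$ depend on them.

Let $\phi(t)$ be the column vector with entries $1/t$ and $1/(t-1)$. Logarithmic differentiation gives rational $2\times2$ matrices $N_0,N_1,N_2$, with sum the identity, such that
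\[
\phi(t_3)\,dt_3\ =\ \sum_{i=0}^2N_i\,\phi(t_i)\,dt_i,
\qquad\text{that is,}\qquad
\frac{\partial t_3}{\partial t_i}\,\phi(t_3)\ =\ N_i\,\phi(t_i).
\]
Choose $i$ with $N_i\neq0$. Then $N_i\phi(t_i)$ is a nonzero multiple of $\phi(t_3)$, so $t_3\in\CC(t_i)$. For $j\neq i$ it follows that $N_j\phi(t_j)=0$, and so $N_j=0$. Hence $N_i$ is the identity and $t_3=t_i$, which is impossible on $X$.

(4) Let $\Lambda$ be the two-dimensional space of $c=(c_0,\dots,c_4)\in\CC^5$ with $\sum c_i=0$ and $\sum c_iu_i=0$ for all $u\in U$. As $U$ contains a separated vector, each nonzero vector of $\Lambda\otimes F$ has at least three nonzero entries. So the set $S$ of coordinates that do not vanish identically on $\Lambda$ has at least four elements. On $V$ we have
\begin{equation}
\label{equation:forms}
\sum_ic_i\frac{dt_i}{t_i}\ =\ \sum_ic_i\frac{dt_i}{t_i-1}\ =\ 0\qquad\text{for }c\in\Lambda.
\end{equation}

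Suppose that $\dim V\ge2$. Then these four linear conditions on $dt_0,\dots,dt_4$ are dependent over $F$. This yields $a,b\in\Lambda\otimes F$, with $b\neq0$, such that $a_i=t_ib_i$ for all $i$. Since the $t_i$ are distinct, $a$ and $b$ form a basis of $\Lambda\otimes F$.

Choose a basis $\alpha,\beta$ of $\Lambda$, and put $r_i=\alpha_i/\beta_i$ for $i\in S$. Comparing the two bases, we find $\gamma\in\mathrm{PGL}_2(F)$ with $t_i=\gamma(r_i)$ for $i\in S$. In particular the $r_i$ are distinct. Let $s_0,s_1,s_\infty$ be the preimages of $0,1,\infty$ under $\gamma$. For a general choice of $\alpha,\beta$, these and the $r_i$ are all finite. Then, for some $\kappa,\kappa'\in F^*$,
\[
t_i=\kappa\,\frac{s_0-r_i}{s_\infty-r_i},\qquad
1-t_i=\kappa'\,\frac{s_1-r_i}{s_\infty-r_i}\qquad\text{for }i\in S.
\]
Consider the nonzero rational function $f(s)=\sum_{i\in S}\beta_i/(s-r_i)$. Since $\sum\beta_i=0$, we have $\sum_{i\in S}\alpha_i/(s-r_i)=sf(s)$; this is the identity behind the Horn--Kapranov uniformization~\cite{Ka}. Taking $c=\beta$ and $c=\alpha$ in \eqref{equation:forms}, we see that neither $f(s_j)\,ds_j$ nor $s_jf(s_j)\,ds_j$ depends on $j\in\{0,1,\infty\}$. As the $s_j$ are distinct, $f(s_j)\,ds_j=0$, so each $s_j$ is constant. Hence $\gamma$ is constant, and so is $t_i$ for each $i\in S$. Since $|S|\ge4$, this contradicts $\dim V\ge2$.
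\end{proof}

Let $L_\nu\colon\CC^8\to\CC^6$ be the linear map, with kernel $W_\nu$, whose coordinates are
\[
\nu_1z_i-\nu_iz_1\qquad\text{and}\qquad\nu_1z_{4+i}-\nu_iz_5,\qquad\text{for }i=2,3,4.
\]
We use Ax's theorem~\cite{Ax} in the following form. Let $F$ be a differential field with constant field $\CC$. Suppose $z_k'=Q_k'/Q_k$ for $1\le k\le m$, where $m\ge1$, and that the $z_k'$ are linearly independent over $\QQ$. Then the $z_k$ and $Q_k$ generate a field of transcendence degree at least $m+1$ over $\CC$.

\begin{lemma}
\label{lemma:ax}
Let $\nu$ be separated, and let $F$ be a differential field with constant field $\CC$. Suppose that $Q\in X(F)$ is nonconstant, and that $z\in F^8$ satisfies $z'=Q'/Q$ coordinatewise. If $\trdeg_\CC\CC(L_\nu z)\le1$, then $\nu$ is exceptional.
\end{lemma}

\begin{proof}
Let $V\subseteq X$ be the subvariety with generic point $Q$. A monomial in $Q$ is constant precisely if the corresponding linear form in $z$ is constant. So the $z_k'$ span a $\QQ$-vector space of dimension $\dim T_V$, and $z$ lies in a translate of $T_V\otimes F$ by a constant vector. The latter implies that $\trdeg_\CC\CC(z)\le1+\dim(T_V\cap W_\nu)$. By Ax's theorem,
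\[
\dim T_V+1\ \le\ \dim V+1+\dim(T_V\cap W_\nu),
\]
which is \eqref{equation:exceptional}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:exceptional}]
We first show that $\calE$ is constructible; differential fields are used in a similar way by Kirby~\cite{Ki}. Let $\KK$ be the differential closure of $\CC$, which has constant field $\CC$. We claim that a separated $\nu$ is exceptional if and only if the system
\begin{equation}
\label{equation:ode}
Q\in X,\qquad Q'\neq0,\qquad\tau'=0,\qquad Q'/Q=\nu\otimes(\xi,\eta)+\theta\tau
\end{equation}
has a solution $Q,\tau\in\KK^8$ and $\xi,\eta,\theta\in\KK$.

Given a solution, replace $\xi,\eta,\theta$ on the right side of the last equation by antiderivatives. This gives a vector $z$ to which Lemma~\ref{lemma:ax} applies.

Conversely, let $V$ satisfy \eqref{equation:exceptional}, so that $\dim L_\nu(T_V)\le\dim V$. Choose $\tau\in T_V$, with $L_\nu\tau\neq0$ if possible, and let $Q_0$ be a smooth point of $V$. Near $Q_0$, the condition $\log(Q/Q_0)\in W_\nu+\CC\tau$ amounts to at most $\dim V-1$ analytic equations on $V$. It therefore holds along a nonconstant holomorphic arc. This solves \eqref{equation:ode} in a field of meromorphic germs, and hence there is a solution in the differentially closed field $\KK$.

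Differentially closed fields of characteristic zero admit effective elimination of quantifiers~\cite{Se}. We apply this to \eqref{equation:ode} and set the derivatives of $\nu$ equal to zero. The result is a computable description of $\calE$ as a constructible set defined over $\QQ$. It remains to prove that $\calE$ is finite.

If not, it is uncountable. There are only countably many pairs $(T_V,\delta(V))$, so a single $V$ satisfies \eqref{equation:exceptional} for infinitely many $\nu\in\calE$. These $\nu$ are pairwise nonproportional. By Lemma~\ref{lemma:defect}\,(1), the defect of $V$ is $1$ or $2$.

\medskip
Case $\delta(V)=2$. The rational space $\{u:u\otimes\CC^2\subseteq T_V\}$ contains all these $\nu$. So it contains a rational two-dimensional subspace $U$ with a separated vector. Cutting $V$ with $U\otimes\CC^2$ gives a subvariety of dimension at least $2$, contrary to Lemma~\ref{lemma:defect}\,(4).

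\medskip
Case $\delta(V)=1$. Here $\dim T_V\le3$ by Lemma~\ref{lemma:defect}\,(3). The space $T_V$ contains nonzero tensors $\nu^{(j)}\otimes\omega^{(j)}$ for $1\le j\le4$, where the $\nu^{(j)}$ are separated and pairwise nonproportional.

Suppose that two of the $\omega^{(j)}$ are multiples of one vector $\omega$. Then $U_0=\{u:u\otimes\omega\in T_V\}$ has dimension at least $2$. If an automorphism $\sigma$ of $\CC$ moved the line $\CC\omega$, then $T_V$ would contain the direct sum of $U_0\otimes\omega$ and $U_0^\sigma\otimes\omega^\sigma$, which is too large. So we may take $\omega\in\QQ^2$. Then $U_0$ is rational, and contains a rational two-dimensional subspace $U$ with a separated vector. Cutting $V$ with $U\otimes\omega$ contradicts Lemma~\ref{lemma:defect}\,(2).

So the $\omega^{(j)}$ are pairwise nonproportional. A linear combination of the first two tensors has rank two unless a coefficient vanishes. Hence the first three tensors are independent, and form a basis of $T_V$; in particular $\dim V=2$. If $\nu^{(1)},\nu^{(2)},\nu^{(3)}$ were independent, then expressing the fourth tensor in this basis would make $\omega^{(4)}$ proportional to another $\omega^{(j)}$. They therefore span a two-dimensional space $U$, and $T_V\subseteq U\otimes\CC^2$. This contradicts Lemma~\ref{lemma:defect}\,(4).
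\end{proof}

\section{Five zeros: an upper bound for the degree}
\label{section:count}

\begin{theorem}
\label{theorem:count}
Let $\nu=(n_1,\dots,n_4)$, where $0<n_1<\dots<n_4$ are integers with greatest common divisor $1$. If $\nu$ is not exceptional, then each $(x,y)\in\calZ(\nu)$ satisfies
\[
[\QQ(x,y):\QQ]\ \ll\ n_4^{1/9}.
\]
\end{theorem}

We require two results on Pfaffian functions, with the terminology of~\cite{BJST}. In both, the constants depend only on the format and degree of the defining functions, and not on their real coefficients. Khovanskii's theorem~\cite{Kh} gives an effective bound for the number of connected components of a set defined by Pfaffian equations. The other result is the effective Pila--Wilkie theorem of Binyamini, Jones, Schmidt, and Thomas \cite[Theorem~1.1]{BJST}:

\begin{lemma}
\label{lemma:PW}
Let $Y$ be a sub-Pfaffian set that has no infinite connected semialgebraic subset, and let $\epsilon>0$. Then $Y$ has at most $cH^\epsilon$ rational points of height at most $H$, for all $H\ge1$. Here $c$ is effectively computable from $\epsilon$ and the format and degree of $Y$.
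\end{lemma}

\begin{proof}[Proof of Theorem~\ref{theorem:count}]
Let $\Omega$ be the set of pairs $(z,\kappa)\in\CC^8\times\RR^6$ such that
\[
|\operatorname{Im}z_k|<2\pi\ \text{ for all }k,\qquad e^z\in X,\qquad L_\nu z=2\pi\ii\,\kappa,
\]
and let $Y\subseteq\RR^6$ be its projection. The real exponential function is Pfaffian. So are $\sin\theta$ and $\cos\theta$ on $(-2\pi,2\pi)$, being polynomials in $\tan(\theta/4)$ and $\cos^2(\theta/4)$. The inequation in the definition of $X$ becomes an equation on adding a variable for a reciprocal. Since $\nu$ enters only through coefficients, $Y$ is sub-Pfaffian of absolutely bounded format and degree.

Suppose that $Y$ has an infinite connected semialgebraic subset. The set $\Omega$ is definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$, which admits definable choice and analytic cell decomposition~\cite{DM}. So there is a real analytic arc $(z(s),\kappa(s))$ in $\Omega$ such that $\kappa(s)$ is nonconstant and lies on an algebraic curve. Lemma~\ref{lemma:ax}, applied to $Q=e^z$ in a field of meromorphic germs, shows that $\nu$ is exceptional. As this is excluded, Lemma~\ref{lemma:PW} applies to $Y$.

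Let $d=[\QQ(x,y):\QQ]$. The $d$ conjugates of $(x,y)$ lie in $\calZ(\nu)$. They give $d$ distinct points of $X$, because the $n_i$ have greatest common divisor $1$. Let $z$ be the principal logarithm of one of these points. The point satisfies $x_i^{n_1}=x_1^{n_i}$ and $y_i^{n_1}=y_1^{n_i}$, so $L_\nu z=2\pi\ii\,\kappa$ with $\kappa\in\ZZ^6$. The entries of $\kappa$ have absolute value at most $n_4$.

If $(\tilde z,\kappa)$ is any point of $\Omega$ with this same $\kappa$, then $\tilde z-z\in W_\nu$. So $e^{\tilde z}$ also arises from a point of $\calZ(\nu)$, and $\calZ(\nu)$ is finite by Theorem~\ref{theorem:degree}. The fiber of $\Omega$ over $\kappa$ is therefore finite, and its cardinality is $\ll1$ by Khovanskii's theorem. Hence $Y$ has $\gg d$ integer points of height at most $n_4$. Now take $\epsilon=1/9$ in Lemma~\ref{lemma:PW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
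Suppose that the entries of $\nu$ have greatest common divisor $1$, and that $\calZ(\nu)\neq\emptyset$. If $\nu$ is exceptional, it belongs to a computable finite set by Theorem~\ref{theorem:exceptional}. Otherwise Theorems~\ref{theorem:degree} and~\ref{theorem:count} give $n_4^{1/8}\ll n_4^{1/9}$. In both cases $n_4\le C$, for an effectively computable integer $C$.

Now let $u$ be as in Lemma~\ref{lemma:shape}\,(2), with zeros $n_0<\dots<n_4$, and let $q$ be the greatest common divisor of their differences. Then
\[
\big((\alpha_1/\alpha_3)^q,\ (\alpha_2/\alpha_3)^q\big)\ \in\ \calZ\Big(\frac{n_1-n_0}{q},\ \dots,\ \frac{n_4-n_0}{q}\Big),
\]
so $n_4-n_0\le Cq$. By Lemma~\ref{lemma:shape}, this covers every recurrence in the statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:main}]
Let $u$ be as in Lemma~\ref{lemma:shape}\,(2), with five zeros $0=n_0<\dots<n_4$. Given any zero $n$, apply the inequality just proved to five zeros that include $0$, $n_1$, and $n$. This shows that $n/n_1$ is a fraction whose numerator and denominator have absolute value at most $C$. In particular, all zeros satisfy $|n|\le Cn_1$.

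If $u$ is primitive, it follows that $n_1$ divides $C!$. So $\nu=(n_1,\dots,n_4)$ lies in a computable finite set. Each $\calZ(\nu)$ is finite by Theorem~\ref{theorem:degree}, and can be computed by elimination. Each of its points determines the sequence \eqref{equation:normal}, and $u$ is equivalent to one of these sequences. Their zeros are found by evaluating them for $|n|\le Cn_1$. Finally, one can decide which of them are primitive, and which are nondegenerate.
\end{proof}

\section{Complete symmetric polynomials in three variables}
\label{section:h}

\begin{theorem}
Conjecture~\ref{conjecture} holds whenever $c\ge C$, where $C$ is the constant of Theorem~\ref{theorem:main}.
\end{theorem}

\begin{proof}
Only sufficiency is at issue. Suppose that the three conditions hold, and that $(\alpha_1,\alpha_2,\alpha_3)\neq0$ is a common zero of $h_a,h_b,h_c$.

If $\alpha_3=0$, then $\alpha_1\alpha_2\neq0$, and $\zeta=\alpha_1/\alpha_2$ satisfies $\zeta\neq1$ and $\zeta^{a+1}=\zeta^{b+1}=\zeta^{c+1}=1$. This contradicts condition~(2). By symmetry, all $\alpha_k$ are nonzero.

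Let $u$ be the ternary recurrence with characteristic roots $\alpha_1,\alpha_2,\alpha_3$ and initial values $(u_0,u_1,u_2)=(0,0,1)$. Then $u_{k+2}=h_k(\alpha_1,\alpha_2,\alpha_3)$ for $k\ge0$, so $u$ vanishes at $0,1,a+2,b+2,c+2$. Since it has two consecutive zeros, it satisfies no recurrence of lower order. By Lemma~\ref{lemma:shape}, the $\alpha_k$ are distinct and $u_n=\sum A_k\alpha_k^n$ with all three $A_k$ nonzero. In case~(2) of that lemma, the proof of Theorem~\ref{theorem:main} gives $c+2\le C$, contrary to our assumption.

Therefore $x=\alpha_1/\alpha_3$ and $y=\alpha_2/\alpha_3$ are roots of unity. Let $m$ be the order of $(x,y)$ in $(\CC^*)^2$. Then $m>2$, since $x,y,1$ are distinct. Write $u$, up to equivalence, in the form \eqref{equation:normal}. For each zero $n$, the number $t'=tx^n$ satisfies $|t'|=|t|$ and $|1-t'|=|1-t|$, so it is one of the two numbers $t$ and $tx$. Since $t'$ determines $y^n$ as well as $x^n$, we get $n\equiv0$ or $1\bmod m$. This contradicts condition~(3).
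\end{proof}

\end{document}
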